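# Communication without Common Randomness – the maximal-error capacity of arbitrarily varying channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The individual channel framework of Lomnitz and Feder shows that the empirical mutual information can be attained without a channel model, provided that the terminals share random bits. We ask what remains when they share none. For the arbitrarily varying channel (AVC) this is the problem of deterministic codes under maximal error, first studied by Kiefer and Wolfowitz in 1962 and solved only for special classes. We prove that the capacity of every finite AVC without state constraints is $\max_P\min\{I_{\min}(P),C_0(G,P)\}$. Here $I_{\min}(P)$ is the worst-case mutual information and $C_0(G,P)$ is the Shannon capacity of the confusability graph within the type $P$. The formula is single-letter for perfect graphs, and so for all channels with at most four inputs. In general it shows that the problem is equivalent to Shannon's zero-error problem, which it was known to contain. The codebooks do not depend on the channel, and they remain reliable when the state depends on past outputs. The same formula holds for channels with quantum outputs.

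## I. Introduction

In the individual channel model of Lomnitz and Feder [1], the rate of a system is a function of the input and output sequences that actually occurred. Their basic theorem is an analogue of Kraft's inequality. It characterizes the achievable rate functions, of which the empirical mutual information is the main example. The theory assumes unlimited common randomness, hidden from the channel, and [1] leaves aside the question of reducing it. This paper determines the cost of removing it altogether, in the standard model of an unknown time-varying channel, the AVC.

An example shows the difficulty. The input is $x\in\mathbb Z_5$. An adversary who knows the message chooses the output from $\{x,x+1\}$, and the output is then erased at random with probability $p<1$.

With common randomness, the rate $(1-p)\log\frac52$ is achievable. Without it, the adversary must be unable to make any two codewords look alike, so the rate is also at most the capacity of the pentagon, $\frac12\log5$ [2], [3]. The two limits call for different codes. Random codes correct erasures optimally, but they avoid confusable pairs only up to the rate $\log\frac53$. Shannon's code $\{(i,2i)\}$ avoids confusable pairs optimally, but adding an outer erasure code costs rate for every $p>0$. We show that there is no tradeoff. The capacity is

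$$\min\left\{\tfrac12\log5,\ (1-p)\log\tfrac52\right\}.\tag{1}$$

Thus the pentagon keeps its full capacity when 12% of the outputs are erased.

The capacity of the AVC is known for randomized codes, and for deterministic codes under average error when the state does not depend on the message. For deterministic codes under maximal error it has remained open [4], [5, Ch. 12]. Kiefer and Wolfowitz [6] determined when it is positive. Ahlswede and Wolfowitz [7] found it for binary outputs, and Ahlswede [8] found it when no two inputs are confusable. Ahlswede also showed that the problem contains the zero-error capacity problem [9]. The best general single-letter lower bound, due to Csiszár and Körner [10], is

$$\max_P\min\left\{I_{\min}(P),\ \min I(X;X')\right\},\tag{2}$$

where the inner minimum is over pairs that have both marginals $P$ and are confusable with probability one. In the example, (2) is at most $\log\frac53$ for the uniform input.

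The objective of this paper is an exact formula for every AVC. We obtain it from a method for removing common randomness that applies to any rate function satisfying the condition of [1].

## II. Overview

Section III gives the definitions. Section IV states the capacity formula (Theorem 1) and proves the converse, which is elementary. The contribution of the paper is the direct part.

Section V constructs a square array of words. Each row is a random code, and can be list decoded up to the mutual information. Each column is a zero-error code for the confusability graph. Such an array is obtained by applying an independent random permutation of the coordinates to each column.

Section VI splits the message into pieces $w_1,\dots,w_B$ and sends, in block $j$, the entry in row $w_j$ and column $w_{j+1}$. A forward pass along the rows reduces each piece to a list of bounded size. A backward pass along the columns selects the correct member of each list. Every block serves both passes, so the selection uses almost no additional time. Theorem 2 gives the performance for a general rate function. Theorem 3 shows that one codebook serves all AVCs at once, and Theorem 4 treats a decoder that does not know which AVC is in force.

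Section VII gives single-letter formulas, the equivalence with the zero-error problem, and the extension to quantum outputs. Section VIII compares the method with earlier ones and lists what is not solved.

## III. Definitions

### A. Notation

The alphabets $\mathcal X,\mathcal Y,\mathcal S$ are finite and logarithms are to base 2. We write $I(P,V)$ for the mutual information of a channel $V$ with input distribution $P$, and $\hat I(\mathbf x;\mathbf y)$ for the empirical mutual information. The set of words of length $m$ and type $P$ is $\mathcal T_m(P)$. A set $A\subseteq\mathcal T_m(P)$ is said to have type $P$ and rate $\frac1m\log|A|$. Distances between distributions are in the maximum norm.

### B. Rate functions

A rate function is a map $R_{\rm emp}:\mathcal T_m(P)\times\mathcal Y^m\to\mathbb R$. Let $\mathbf X$ be uniform on $\mathcal T_m(P)$. Following [1], we say that the *intrinsic redundancy* of $R_{\rm emp}$ is at most $\mu$ if

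$$\Pr\{R_{\rm emp}(\mathbf X,\mathbf y)\ge r\}\le2^{-m(r-\mu)}\qquad\text{for all }\mathbf y,\ r.\tag{3}$$

By [1, Theorem 1], every rate function that is achievable with this prior, common randomness and error probability $\epsilon$ satisfies (3) with $\mu=\frac1m\log\frac1{1-\epsilon}$.

The empirical mutual information satisfies (3) with

$$\mu_m=|\mathcal X|(|\mathcal Y|+1)\frac{\log(m+1)}m.\tag{4}$$

Indeed, for a given $\mathbf y$ there are at most $(m+1)^{|\mathcal X||\mathcal Y|}$ joint types. Each one with $\hat I\ge r$ accounts for at most $2^{m(H(P)-r)}$ words, and $|\mathcal T_m(P)|\ge(m+1)^{-|\mathcal X|}2^{mH(P)}$.

### C. Channels and deterministic codes

An AVC is a family of channels $W(y|x,s)$, $s\in\mathcal S$. The word $\mathbf x$ and the state sequence $\mathbf s$ produce the output law $\prod_iW(y_i|x_i,s_i)$.

**Definition 1 (Capacity).** A deterministic code assigns a word in $\mathcal X^n$ to each message, and a message to each word in $\mathcal Y^n$. Its maximal error is the largest error probability over all messages and all $\mathbf s\in\mathcal S^n$. The capacity $C_\epsilon$ is the supremum of the rates that are attained, for all large $n$, with maximal error at most $\epsilon$.

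Let $\mathcal W(a)$ be the convex hull of $\{W(\cdot|a,s):s\in\mathcal S\}$, and put

$$I_{\min}(P)=\min\{I(P,V):\ V(\cdot|a)\in\mathcal W(a)\text{ for all }a\}.$$

This is a continuous function of $P$. Two inputs $a,b$ are *confusable* if $\mathcal W(a)\cap\mathcal W(b)\ne\emptyset$. The graph $G$ joins distinct confusable inputs.

Our direct results allow channels with arbitrary memory.

**Definition 2 (Consistent law).** A channel law assigns to each $\mathbf x\in\mathcal X^n$ a distribution on $\mathcal Y^n$. It is *consistent* with the AVC if, for all $\mathbf x$ and $i$, the conditional distribution of $Y_i$ given $Y^{i-1}$ lies in $\mathcal W(x_i)$.

A consistent law describes an adversary who knows the entire codeword and observes the past outputs.

### D. Separated sets

For a relation $D\subseteq\mathcal X\times\mathcal X$, let $d_D(\mathbf u,\mathbf v)$ be the number of indices $i$ with $(u_i,v_i)\in D$. A set of words is *$D$-separated* if $d_D(\mathbf u,\mathbf v)\ge1$ for every ordered pair of distinct words in it.

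**Definition 3 (Capacity within a type).**

$$C_0(D,P)=\lim_{\xi\downarrow0}\ \sup\{\text{rate of }A:\ A\text{ is }D\text{-separated and has a type within }\xi\text{ of }P\}.$$

We write $C_0(G,P)$ when $D$ is the set $D_G$ of non-confusable pairs.

This quantity was introduced for graphs in [10], and its directed version is studied in [11]. Cartesian powers of $A$ preserve its type, rate and separation, so the length may be taken arbitrarily large. The function $C_0(D,\cdot)$ is upper semicontinuous by definition, and concave by concatenation. Since the number of types is polynomial, $\max_PC_0(G,P)=\log\Theta(G)$, where $\Theta$ is the Shannon capacity of a graph.

### E. Discussion

For a fixed message, the error probability is affine in the output law of each letter. A code with maximal error $\epsilon$ therefore has error at most $\epsilon$ under every product law whose $i$-th factor lies in $\mathcal W(x_i)$.

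With common randomness, the best rate over all consistent laws is $\max_PI_{\min}(P)$. It is attained by the rate function $\hat I$ of [1], and it cannot be exceeded because every memoryless $V$ in the definition of $I_{\min}$ is consistent. This is the benchmark for deterministic codes.

## IV. Fundamental limits without common randomness

### A. The capacity formula

**Theorem 1.** *For every AVC and every $0<\epsilon<\frac12$,*

$$C_\epsilon=\max_P\min\{I_{\min}(P),\ C_0(G,P)\}.\tag{5}$$

*Every smaller rate is attained with an error probability that decays exponentially in $n$, uniformly over all messages and all consistent channel laws.*

Removing common randomness thus has only one effect: it caps the rate at $C_0(G,P)$. The maximum in (5) is attained by upper semicontinuity. We prove the converse here. The direct part is contained in Theorem 3.

### B. Proof of the converse

Consider codes of rate at least $R$ and maximal error at most $\epsilon<\frac12$.

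Suppose that two messages have codewords $\mathbf u,\mathbf v$ that are confusable in every coordinate. Choose $q_i\in\mathcal W(u_i)\cap\mathcal W(v_i)$. By Section III-E, each of the two disjoint decoding sets has probability at least $1-\epsilon$ under $\prod_iq_i$, which is impossible. Hence the codewords are distinct and form a $D_G$-separated set.

Pass to a subcode of one type $P_n$, losing a polynomial factor in size, and then to a subsequence with $P_n\to P$. Definition 3 gives $R\le C_0(G,P)$.

Let $V$ attain $I_{\min}(P)$. The subcodes have maximal error at most $\epsilon$ over the memoryless channel $V$. The strong converse for constant composition codes [5, Ch. 6] bounds their rates by $I(P_n,V)+o(1)$. Hence $R\le I_{\min}(P)$. ∎

## V. Constructions

### A. The column code

We need a zero-error code whose words are separated in many coordinates, and which works for several relations at once. The second property is the theorem of Gargano, Körner and Vaccaro [11]. Step 2 below is a version of their argument.

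**Lemma 1.** *Let $\mathcal D$ be a nonempty set of relations with $C_0(D,P)>\rho>0$ for all $D\in\mathcal D$, and let $\xi>0$. There are a type $P'$ within $\xi$ of $P$, an integer $\ell$ and a number $\delta>0$ with the following property. For every sufficiently large multiple $m$ of $\ell$, some $A\subseteq\mathcal T_m(P')$ of size $\lceil2^{m\rho}\rceil$ satisfies*

$$d_D(\mathbf u,\mathbf v)\ge\delta m\qquad\text{for all }D\in\mathcal D\text{ and all distinct }\mathbf u,\mathbf v\in A.$$

*Proof.* *Step 1: a common type.* Fix $\rho_1$ with $\rho<\rho_1<\min_DC_0(D,P)$. For each $D$ take a $D$-separated set of rate above $\rho_1$ and type within $\zeta$ of $P$. By taking powers, give all these sets the same length $m_0$.

Let $n_a$ be the largest number of occurrences of the letter $a$ among their types. Append to the words of each set a fixed suffix that brings the count of each $a$ to $n_a$. The sets now have a common type $P'$ and a common length, which is at most $m_0(1+|\mathcal X|\zeta)$. For small $\zeta$, their rates exceed $\rho$ and $P'$ is within $\xi$ of $P$.

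*Step 2: merging two sets.* Suppose that $A_1,A_2$ have type $P'$ and rates at least $\rho'>\rho$, and that $A_i$ is separated for every relation in $\mathcal D_i$. We construct a set of type $P'$ and rate above $\rho$ that is separated for $\mathcal D_1\cup\mathcal D_2$.

By taking powers, assume that both sets lie in $\mathcal T=\mathcal T_m(P')$, with $m$ large. A random coordinate permutation of $A_i$ contains a given word with probability $|A_i|/|\mathcal T|$. Hence

$$N=\left\lceil|\mathcal T|\,2^{-m\rho'}(1+\ln|\mathcal T|)\right\rceil$$

independent copies cover $\mathcal T$ with positive probability. So there are maps $c_i:\mathcal T\to\mathbb Z_N$ whose fibres are separated for $\mathcal D_i$. Fix $m$ so large that $\frac1m\log(|\mathcal T|/N)>\rho$.

Give each $(\mathbf z_1,\dots,\mathbf z_k)\in\mathcal T^k$ the signature

$$\big(c_1(\mathbf z_1),\ c_1(\mathbf z_2)-c_2(\mathbf z_1),\ \dots,\ c_1(\mathbf z_k)-c_2(\mathbf z_{k-1}),\ c_2(\mathbf z_k)\big)\in\mathbb Z_N^{k+1}.$$

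Take two distinct tuples with the same signature. In the first position where they differ, their words have the same value of $c_1$. In the last such position, their words have the same value of $c_2$. The tuples are therefore separated for both families. Some signature is shared by at least $|\mathcal T|^k/N^{k+1}$ tuples, and for large $k$ this set has rate above $\rho$.

Repeating this step finitely many times gives a set $A_0$ of type $P'$, some length $\ell$ and rate above $\rho$, separated for all of $\mathcal D$.

*Step 3: distance.* Let $0<\delta'<\frac12$. By the Gilbert–Varshamov bound, there is a code of length $k$ over the alphabet $A_0$ with Hamming distance at least $\delta'k$ and at least $|A_0|^{k(1-\delta')}2^{-kh(\delta')}$ words, where $h$ is the binary entropy. For small $\delta'$ this number exceeds $2^{k\ell\rho}$. Take $m=k\ell$ and $\delta=\delta'/\ell$, and discard surplus words. ∎

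### B. The array

Let $A\subseteq\mathcal T_m(P)$ have rate $\rho$, and let $R_{\rm emp}$ satisfy (3). For $0<\eta\le\log(|\mathcal X||\mathcal Y|)$ put

$$\theta=\rho+\mu+\eta,\qquad L=\left\lfloor\frac{\log(|\mathcal X||\mathcal Y|)}\eta\right\rfloor.\tag{6}$$

**Lemma 2.** *There are coordinate permutations $\sigma_v$, $v\in A$, such that for every $u\in A$ and every $\mathbf y\in\mathcal Y^m$,*

$$\big|\{v\in A:\ R_{\rm emp}(\sigma_vu,\mathbf y)\ge\theta\}\big|\le L.\tag{7}$$

*Proof.* Draw the permutations independently and uniformly. For a fixed $u$, the words $\sigma_vu$, $v\in A$, are independent and uniform on $\mathcal T_m(P)$. By (3), the probability that (7) fails for a given pair $(u,\mathbf y)$ is at most

$$\big(|A|\,2^{-m(\theta-\mu)}\big)^{L+1}=2^{-m\eta(L+1)}<(|\mathcal X||\mathcal Y|)^{-m}.$$

There are at most $(|\mathcal X||\mathcal Y|)^m$ such pairs. ∎

We regard $\sigma_vu$ as the entry in row $u$ and column $v$. By (7), every row is a list code for every individual output sequence. Every column is a permuted copy of $A$, so

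$$d_D(\sigma_vu,\sigma_vu')=d_D(u,u').\tag{8}$$

The permutations are now fixed, and may be known to the adversary.

## VI. A deterministic scheme

### A. The scheme

Let $D$ be a symmetric relation. A family of *tests* for $D$ consists of functions $f_{ab}:\mathcal Y\to[-1,1]$ with $f_{ba}=-f_{ab}$, and with $f_{ab}=0$ for $(a,b)\notin D$. A channel law has *margin* $\gamma>0$ if, for every input $\mathbf x$ and every $i$,

$$\mathbb E\big[f_{x_ib}(Y_i)\,\big|\,Y^{i-1}\big]\ge\gamma\qquad\text{whenever }(x_i,b)\in D.\tag{9}$$

Disjoint compact convex sets are strictly separated by a hyperplane. Hence every AVC has tests for $D_G$ under which all its consistent laws have a common positive margin.

We say that $\mathbf u$ *beats* $\mathbf u'$ on $\mathbf y$ if $\sum_if_{u_iu'_i}(y_i)>0$. By antisymmetry, two words cannot beat each other.

**Encoding.** The message is $w=(w_1,\dots,w_B)\in A^B$. Set $w_0=w_{B+1}=u_*$, a fixed element of $A$. The encoder sends the $B+1$ blocks

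$$\mathbf x_j=\sigma_{w_{j+1}}w_j,\qquad j=0,\dots,B.\tag{10}$$

The length is $(B+1)m$ and the rate is $\rho B/(B+1)$. Let $\mathbf y_j$ be the output in block $j$.

**Forward pass.** Set $\mathcal L_0=\{u_*\}$. For $j=0,\dots,B-1$ set

$$\mathcal L_{j+1}=\{v\in A:\ R_{\rm emp}(\sigma_vu,\mathbf y_j)\ge\theta\text{ for some }u\in\mathcal L_j\}.$$

**Backward pass.** Set $\hat w_{B+1}=u_*$. For $j=B,\dots,1$, write $\sigma=\sigma_{\hat w_{j+1}}$. Let $\hat w_j$ be the element $u\in\mathcal L_j$ such that $\sigma u$ beats $\sigma u'$ on $\mathbf y_j$ for every other $u'\in\mathcal L_j$. There is at most one such element. If there is none, the decoder outputs a fixed message.

### B. The performance of the scheme

**Theorem 2.** *Suppose that $d_D(u,u')\ge d\ge1$ for all distinct $u,u'\in A$. Let $R_{\rm emp}$ be any rate function satisfying (3), and let $\theta,L$ be as in (6). For every message $w$ and every channel law with margin $\gamma$,*

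$$\Pr\Big\{\hat w\ne w\ \text{ and }\min_{0\le j<B}R_{\rm emp}(\mathbf x_j,\mathbf Y_j)\ge\theta\Big\}\le BL^Be^{-\gamma^2d/2}.\tag{11}$$

As in [1], the guarantee applies whenever the observed rate function exceeds the transmission rate by a small overhead. Here this is required in each block. The only assumption on the channel is (9), and the margin affects the error probability but not the rate.

*Proof.* By (7), $|\mathcal L_j|\le L^j$ for every output sequence. Moreover, $\mathcal L_j$ is a function of $\mathbf y_0,\dots,\mathbf y_{j-1}$ alone.

Fix $w$. Let $E_j$ be the event that $\mathbf x_j$ fails to beat $\sigma_{w_{j+1}}u$ on $\mathbf Y_j$ for some $u\in\mathcal L_j\setminus\{w_j\}$. Condition on the outputs of blocks $0,\dots,j-1$. This fixes the list, and hence the competing words.

By (8), the sum that compares $\mathbf x_j$ with a given competitor has $k\ge d$ terms whose letter pairs are in $D$, and its other terms vanish. Each of these $k$ terms lies in $[-1,1]$ and, by (9), has conditional mean at least $\gamma$ given the past. By the Azuma–Hoeffding inequality, the sum is nonpositive with probability at most $e^{-\gamma^2k/2}$. Therefore

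$$\Pr(E_j)\le L^je^{-\gamma^2d/2}.$$

Now suppose that $R_{\rm emp}(\mathbf x_j,\mathbf Y_j)\ge\theta$ for all $j<B$, and that no $E_j$ occurs. Forward induction gives $w_j\in\mathcal L_j$ for all $j\le B$. If $\hat w_{j+1}=w_{j+1}$, the decoder uses the correct column in block $j$, and $w_j$ wins all its comparisons. Backward induction gives $\hat w=w$. Summing $\Pr(E_j)$ over $j=1,\dots,B$ proves (11). ∎

### C. One codebook for all channels

**Theorem 3.** *Fix $\mathcal X,\mathcal Y$, a distribution $P$, and $R,\Delta>0$. There are codebooks of rate at least $R$, for all large $n$, that depend only on these data and have the following property. For every AVC with*

$$\min\{I_{\min}(P),\ C_0(G,P)\}\ge R+\Delta,\tag{12}$$

*there are deterministic decoders whose error probability decays exponentially in $n$, uniformly over messages and consistent laws.*

*Proof.* We may assume that some AVC satisfies (12). Let $\mathcal D$ be the set of all relations with $C_0(D,P)\ge R+\Delta$. Apply Lemma 1 with $\rho=R+\Delta/4$, taking $\xi$ so small that $|I(P',V)-I(P,V)|\le\Delta/8$ for every channel $V$.

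Choose $B$ with $\rho B/(B+1)>R$. Use the scheme with $R_{\rm emp}=\hat I$ and $\eta=\Delta/4$. Then $B$ and $L$ do not depend on $m$, and by (4) the threshold $\theta$ tends to $R+\Delta/2$. The codebook does not depend on the AVC.

Take an AVC satisfying (12). Since $D_G\in\mathcal D$, the bound (11) holds with $d=\delta m$ and is exponentially small. It remains to bound the probability that $\hat I<\theta$ in some block.

Fix a block. Let $q_i\in\mathcal W(x_i)$ be the conditional law of its $i$-th output, given all earlier outputs. Let $V(\cdot|a)$ be the average of the $q_i$ over the positions with $x_i=a$, or any element of $\mathcal W(a)$ if there are none. The channel $V$ is random, but by convexity $V(\cdot|a)\in\mathcal W(a)$ always. Hence

$$I(P',V)\ge R+7\Delta/8.$$

For each $(a,y)$, the number of occurrences of this pair in the block, minus $mP'(a)V(y|a)$, is a sum of martingale differences in $[-1,1]$. The joint type of the block is therefore within $\zeta$ of $P'\times V$, except with probability at most $2|\mathcal X||\mathcal Y|e^{-\zeta^2m/2}$. For a small fixed $\zeta$, uniform continuity of mutual information then gives $\hat I\ge R+3\Delta/4$, which exceeds $\theta$ for large $m$. A union bound over the blocks completes the error estimate.

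For a general $n$, use the largest multiple $m$ of $\ell$ with $(B+1)m\le n$, and pad with a bounded number of fixed letters. ∎

This completes the proof of Theorem 1.

### D. Comments on the proof

The column code alone would not suffice. Each comparison fails with probability up to $e^{-\gamma^2\delta m/2}$, and $\delta$ must vanish as the rate approaches $C_0(G,P)$. A union bound over a whole column is therefore useless. The forward pass reduces the number of comparisons to a constant.

The order in time also matters. The list for $w_j$ is complete before block $j$ begins. An adversary who observes the noise in that block can no longer add a competitor that the noise favours.

### E. A decoder that does not know the model

Suppose that one of $K$ AVCs, with hulls $\mathcal W_k(a)$, governs the whole transmission, and neither terminal knows which. The maximal error is now also taken over $k$. Put

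$$D_{kl}=\{(a,b):\ \mathcal W_k(a)\cap\mathcal W_l(b)=\emptyset\}.$$

**Theorem 4.** *For $0<\epsilon<\frac12$, the capacity of this family is*

$$\max_P\min\Big\{\min_kI_{\min}^{(k)}(P),\ \min_{k,l}C_0(D_{kl},P)\Big\}.$$

*Proof.* If $d_{D_{kl}}(\mathbf u,\mathbf v)=0$, then $\mathbf u$ under model $k$ and $\mathbf v$ under model $l$ can produce the same output law. The argument of Section IV-B therefore gives every bound in the minimum, with the same limiting type $P$.

For the direct part, use the codebook of Theorem 3. It is separated for every relation with $C_0(D,P)\ge R+\Delta$, symmetric or not. For $(a,b)\in D_{kl}$, choose $f^{kl}_{ab}=-f^{lk}_{ba}$ with values in $[-1,1]$ and with mean at least $\gamma>0$ on $\mathcal W_k(a)$. Set the other tests to zero.

The forward pass is unchanged. In the backward pass, select $u\in\mathcal L_j$ if there is a $k$ such that $\sigma u$ beats $\sigma u'$ under the tests $f^{kl}$, for all $l$ and all other $u'\in\mathcal L_j$. Antisymmetry again allows at most one such $u$. Taking $k$ to be the true model, the proof of Theorem 2 applies with $K$ times as many comparisons. The estimate for $\hat I$ is unchanged. ∎

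This formula contains both the capacity of a finite compound memoryless channel and the zero-error compound capacity studied in [11], [12].

## VII. Examples and consequences

Write $C$ for the value in (5).

### A. The pentagon with erasures

In the example of Section I, $G$ is the five-cycle. If the adversary chooses the two outputs with equal probability, then $I(P,V)\le(1-p)(\log5-1)$ for every $P$. For uniform $P$, every admissible $V$ gives at least this value, because an unerased output leaves at most two possible inputs.

Also, $C_0(G,P)\le\frac12\log5$ by [3]. Equality holds for uniform $P$, by concatenating the words $(i,2i)$ in equal proportions. The uniform distribution thus maximizes both terms of (5), which proves (1). The capacity equals $\frac12\log5$ for all $p\le0.121$.

### B. Perfect graphs

**Corollary 1.** *If $G$ is perfect, then*

$$C=\max_P\min\Big\{I_{\min}(P),\ \min I(X;K)\Big\},\tag{13}$$

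*where $X\sim P$ and the inner minimum is over random cliques $K$ of $G$ that contain $X$. This covers every AVC with at most four inputs, and every AVC with five inputs whose graph is not the pentagon.*

*Proof.* Let $J$ be a random independent set of $G$ that contains $X$. Fix a sequence of independent sets with type close to that of $J$, and take all words of the corresponding conditional type. They form a separated set, so $C_0(G,P)\ge H(X|J)$.

A separated set is also a zero-error code for any channel $X\to K$, so $C_0(G,P)\le I(X;K)$. For perfect graphs, $\min I(X;J)+\min I(X;K)=H(P)$ for every $P$ [13]. The two bounds therefore meet. The pentagon is the only imperfect graph on at most five vertices. ∎

**Corollary 2.** *Suppose that $G$ is perfect and that $\bigcap_{a\in K}\mathcal W(a)\neq\emptyset$ for every clique $K$. Then $C=\max_PI_{\min}(P)$, so common randomness gives no gain over consistent laws.*

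*Proof.* For each clique $K$ choose $q_K$ in the intersection, and draw $Y$ from $q_K$. By convexity, the channel $X\to K\to Y$ has its rows in the sets $\mathcal W(a)$. Hence $I_{\min}(P)\le I(X;Y)\le I(X;K)$, and (13) applies. ∎

The hypothesis holds for binary outputs, where the sets $\mathcal W(a)$ are intervals, and for graphs without edges. This recovers the theorems of [7] and [8]. It also holds whenever $G$ is bipartite. In particular, an AVC with three inputs has capacity zero if all pairs are confusable, and capacity $\max_PI_{\min}(P)$ otherwise.

### C. Equivalence with the zero-error problem

By [9], any general formula for $C$ must account for the Shannon capacity of graphs. Theorem 1 gives the reverse reduction.

**Corollary 3.** *The following two tasks are reducible to each other: computing $\Theta(G)$ to any given accuracy for every graph, and computing $C$ to any given accuracy for every AVC with rational transition probabilities.*

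The proof is in Appendix A.

### D. Quantum outputs

Let $W(x,s)$ be density operators on a finite-dimensional space. The output is $\bigotimes_iW(x_i,s_i)$, and the decoder is a measurement [14]. Define $\mathcal W(a)$ and $G$ as before, and define $I_{\min}$ using the Holevo information.

**Theorem 5.** *The capacity of this channel, for deterministic encoding and vanishing maximal error, is given by (5).*

The two-pass decoder cannot be used here, because forming the lists would disturb the outputs. Appendix B gives a different decoder for a code of the form (10).

## VIII. Comments & further research

### A. Comparison with previous results and techniques

The converse uses classical arguments, and both quantities in (5) appear in [10]. That $I_{\min}(P)$ can be approached with lists of constant size is due to Ahlswede [15]. Block Markov coding with backward decoding is familiar from multiuser theory [16].

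The closest idea is the chaining argument of [11], which satisfies one zero-error requirement at the first difference between two messages and another at the last. The code (10) uses the first difference for list decoding and the last for separation. The further ingredients are the array of Lemma 2, and the observation that a list fixed in advance can be resolved through noise by a very small separation. To our knowledge, the achievability of (5) is new, including its single-letter cases beyond those covered by [7], [8] and [10].

### B. What remains open

We do not evaluate $C_0(G,P)$ for general graphs. Corollary 3 shows that this is the only remaining difficulty for the unconstrained AVC.

We also do not treat a constraint on the total cost of the states. The adversary may then concentrate on a few blocks, and the problem contains the rate–distance problem of coding theory. Finally, Theorem 2 concerns a fixed rate without feedback. It does not characterize the adaptively achievable rate functions, a separate question raised in [1].

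## Appendix

### A. Proof of Corollary 3

Given a graph, let the outputs be its vertices and edges. Let a state assign to each input either itself or an edge containing it. This AVC is deterministic, so maximal error below one means zero error, and $C=\log\Theta(G)$. This is the reduction of [9].

For the other direction, $G$ is found from the AVC by linear programming. For positive integers $\nu(a)$, let $G_\nu$ have the vertices $(a,c)$ with $1\le c\le\nu(a)$. Two vertices $(a,c),(a',c')$ are non-confusable if $(a,a')\in D_G$, or if $a=a'$ and $c\ne c'$. We claim that

$$\log\Theta(G_\nu)=\max_P\Big[C_0(G,P)+\sum_aP(a)\log\nu(a)\Big].\tag{14}$$

All the lifts of the words of a separated set form a separated set, which gives "$\ge$".

For "$\le$", take a separated set for $G_\nu$. At a polynomial loss, assume that the projections of its words to $\mathcal X^n$ have one type $P_n$. Choose $c(i,a)\in\{1,\dots,\nu(a)\}$ uniformly and independently, and keep the words with $c_i=c(i,a_i)$ for all $i$. Each word is kept with probability $\prod_a\nu(a)^{-nP_n(a)}$. The projections of the kept words are distinct and $D_G$-separated. Passing to a convergent subsequence of types proves (14).

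Since $C_0(G,\cdot)$ is concave and upper semicontinuous, Legendre duality gives

$$C_0(G,P)=\inf_\nu g_\nu(P),\qquad g_\nu(P)=\log\Theta(G_\nu)-\sum_aP(a)\log\nu(a).$$

Integer weights suffice because the vectors $\log\nu$, up to a common additive constant, are dense in $\mathbb R^{\mathcal X}$.

Put $U_k=\max_P\min\{I_{\min}(P),\min_{\nu\le k}g_\nu(P)\}$. These numbers can be computed from values of $\Theta$. They decrease, and they are at least $C$. If $P$ is a limit point of their maximizers, then $I_{\min}(P)$ and every $g_\nu(P)$ are at least $\lim U_k$. Hence $U_k\downarrow C$.

For lower bounds, enumerate the separated sets $A$ that have a single type $P'$, and evaluate $\min\{I_{\min}(P'),\text{rate of }A\}$. By Definition 3 and continuity of $I_{\min}$, the supremum of these values is $C$. Run both procedures until the bounds are within the required accuracy. ∎

### B. Proof of Theorem 5

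The converse is that of Section IV-B, with Fano's inequality and the Holevo bound in place of the strong converse.

For the direct part, fix $0<\rho<\theta<\min\{I_{\min}(P),C_0(G,P)\}$. Take $A$ from Lemma 1 for the relation $D_G$, with $P'$ so close to $P$ that $I_{\min}(P')>\theta$. Write $W_{\mathbf x,\mathbf s}=\bigotimes_iW(x_i,s_i)$.

*Step 1: projectors.* We use Hayashi's construction [17]. There is an invertible state $\omega_m$ on $m$ outputs that is a linear combination of the permutation operators and commutes with all of them. It satisfies $\tau\le\kappa\omega_m$ for every permutation-invariant state $\tau$, where $\kappa$ is an increasing polynomial in $m$.

For $\mathbf x\in\mathcal T_m(P')$, let $\omega_{\mathbf x}$ be the tensor product of the states $\omega_{mP'(a)}$, each placed on the positions where $x_i=a$. It commutes with $\omega_m$. Let $\Pi(\mathbf x)$ be the spectral projector $\{\omega_{\mathbf x}\ge2^{m\theta}\omega_m\}$. The average of $\omega_{\mathbf x}$ over the type class is permutation invariant, so

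$$\mathbb E\,\Pi(\mathbf X)\le2^{-m\theta}\omega_m^{-1/2}(\mathbb E\,\omega_{\mathbf X})\,\omega_m^{-1/2}\le\kappa2^{-m\theta}\,\mathbb 1.\tag{15}$$

Let $V(a)\in\mathcal W(a)$, $V_{\mathbf x}=\bigotimes_iV(x_i)$ and $0<t<1$. The state $V_{\mathbf x}$ commutes with $\omega_{\mathbf x}$ and is at most $\kappa^{|\mathcal X|}\omega_{\mathbf x}$. Also $\mathbb 1-\Pi(\mathbf x)\le2^{tm\theta}\omega_{\mathbf x}^{-t}\omega_m^t$. Thus

$$\operatorname{tr}V_{\mathbf x}(\mathbb 1-\Pi(\mathbf x))\le\kappa^{|\mathcal X|}2^{tm\theta}\operatorname{tr}V_{\mathbf x}^{1-t}\omega_m^t.$$

The last trace is constant on the type class. Averaging over i.i.d. words of law $P'$ and applying Hölder's inequality bounds it by

$$(m+1)^{|\mathcal X|}\Big\|\sum_aP'(a)V(a)^{1-t}\Big\|_{1/(1-t)}^m=(m+1)^{|\mathcal X|}2^{-tm\chi_{1-t}(P',V)}.$$

Here $\chi_{1-t}$ is the Petz–Rényi information, which increases to the Holevo information as $t\downarrow0$. By Dini's theorem the convergence is uniform in $V$. A small fixed $t$ therefore gives an exponentially small bound, uniformly in $V$.

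The quantity $\operatorname{tr}W_{\mathbf x,\mathbf s}(\mathbb 1-\Pi(\mathbf x))$ depends only on the joint type of $(\mathbf x,\mathbf s)$. Drawing the states independently from the conditional type produces a state of the form $V_{\mathbf x}$, and reproduces this joint type with probability at least $(m+1)^{-|\mathcal X||\mathcal S|}$. Hence, for some $c>0$, all large $m$ and all $\mathbf s$,

$$\operatorname{tr}W_{\mathbf x,\mathbf s}(\mathbb 1-\Pi(\mathbf x))\le2^{-cm}.\tag{16}$$

*Step 2: the array.* The matrix Chernoff bound [18] states that independent random projectors in dimension $N$, whose expectations sum to at most $\mathbb 1$, have a sum of norm above $L$ with probability at most $Ne^{e-1-L}$. By (15), it applies to each row of a random array when $m$ is large. A union bound over the rows gives permutations with

$$\sum_{v\in A}\Pi(\sigma_vu)\le L\,\mathbb 1\quad\text{for all }u\in A,\qquad L=O(m).\tag{17}$$

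Encode by (10), with $B$ fixed.

*Step 3: pairs of messages.* For a message $w$, let $\Pi_w=\bigotimes_{j=0}^B\Pi(\mathbf x_j(w))$, and let $\Pi_w^{<j}$ be the product of the factors $0,\dots,j-1$. Let $j(w,w')$ be the last index at which $w$ and $w'$ differ. Summing (17) successively over $w'_j,\dots,w'_1$ gives

$$\sum_{w':\,j(w,w')=j}\Pi_{w'}^{<j}\le L^j\,\mathbb 1.\tag{18}$$

In block $j=j(w,w')$, the two codewords lie in the same column. Choose the tests $f_{ab}$ as Hermitian operators of norm at most one. The sign of their sum over this block gives projectors $F_{ww'}$ and $F_{w'w}=\mathbb 1-F_{ww'}$, deciding for $w$ and for $w'$ respectively. By Hoeffding's inequality, both errors are at most $e^{-\gamma^2\delta m/2}$ for all state sequences.

Let $\tau_{w,\mathbf s}=\Pi_wW_{\mathbf x(w),\mathbf s}\Pi_w$. This operator is a tensor product over the blocks. By (16) and the gentle measurement lemma, each factor is within $2^{1-cm/2}$ of the original factor in trace norm. Put $\beta=e^{-\gamma^2\delta m/2}+2^{1-cm/2}$ and $Z_{ww'}=\Pi_{w'}^{<j}\otimes F_{w'w}\otimes\mathbb 1$, with $j=j(w,w')$. The product structure and (18) give

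$$\sum_{w'\ne w}\operatorname{tr}\tau_{w,\mathbf s}Z_{ww'}\le BL^B\beta.\tag{19}$$

*Step 4: the decoder.* By the minimax theorem, it suffices to find a measurement with uniformly small average error for each prior $p(w,\mathbf s)$. Put $\Gamma_w=\sum_{\mathbf s}p(w,\mathbf s)\tau_{w,\mathbf s}$.

List the eigenvectors of all the $\Gamma_w$ with positive eigenvalue, in nonincreasing order of eigenvalue, an ordering also used in [19]. Test their rank-one projectors in turn, and output the message of the first one accepted. By Gao's union bound [20], when the input is a listed vector $e$, the error probability is at most $4\sum_{e'}|\langle e,e'\rangle|^2$, summed over the earlier vectors. Vectors of the same message contribute zero.

Let $\Lambda_w^z$ be the spectral projector $\{\Gamma_w>z\}$. Each pair of eigenvectors is weighted by the smaller of its two eigenvalues. The total error for the operators $\Gamma_w$ is therefore at most

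$$4\sum_{\{w,w'\}}\int_0^\infty\operatorname{tr}\Lambda_w^z\Lambda_{w'}^z\,dz,\tag{20}$$

where the sum is over unordered pairs of distinct messages. Since $\Lambda_w^z\le\Pi_w\le\Pi_w^{<j}\otimes\mathbb 1$,

$$\begin{aligned}\operatorname{tr}\Lambda_w^z\Lambda_{w'}^z=\|\Lambda_w^z\Lambda_{w'}^z\|_2^2&\le2\|\Lambda_w^zF_{w'w}\Lambda_{w'}^z\|_2^2+2\|\Lambda_w^zF_{ww'}\Lambda_{w'}^z\|_2^2\\&\le2\operatorname{tr}\Lambda_w^zZ_{ww'}+2\operatorname{tr}\Lambda_{w'}^zZ_{w'w}.\end{aligned}$$

Now $\int_0^\infty\Lambda_w^z\,dz=\Gamma_w$, so (19) bounds (20) by $8BL^B\beta$. Returning from $\tau_{w,\mathbf s}$ to the true output states adds at most $(B+1)2^{1-cm/2}$. Since $L=O(m)$ and $B$ is fixed, the error tends to zero exponentially, uniformly in the prior. The rate $\rho B/(B+1)$ can be made arbitrarily close to (5). ∎
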